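\documentclass[reqno]{amsart}
\usepackage{fullpage,parskip,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator*{\LIM}{LIM}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\act}{\triangleleft}

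\begin{document}

\title{A Nevo--Zimmer theorem for actions of $q$-deformed compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_q$, $0<q<1$, be the $q$-deformation of a compact simply connected simple Lie group of rank at least two. We prove that an ergodic braided-commutative Yetter--Drinfeld $K_q$-algebra either has a state invariant under the whole Drinfeld double, or contains a quantum flag manifold. Consequently, a unitary tensor functor from $\Rep K_q$ to a C$^*$-tensor category with simple unit either preserves quantum dimensions or factors through a proper Levi subgroup. In particular, every non-Kac compact quantum group monoidally equivalent to $K_q$ comes from a proper Levi subgroup. If $q$ is not an algebraic integer, all of them come from Levi subgroups whose simple factors have rank one. We also obtain a dichotomy for actions of the discrete dual of $K_q$ on factors.
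\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

In \cite{DCDR24}, De Commer and De Ro showed that a co-amenable compact quantum group, and likewise an amenable discrete quantum group, can act non-amenably on a von Neumann algebra. Their examples are not of Kac type, and they point to the representation category as the natural setting for further study. This leads to the problem of describing how the representation category of a non-Kac quantum group can act. We consider this problem for the $q$-deformation $K_q$ of a compact simply connected semisimple Lie group $K$, with $0<q<1$.

An action of the discrete dual $\hat K_q$ on a factor gives a unitary tensor functor $\Pi:\Rep K_q\to\cD$ into a rigid C$^*$-tensor category with simple unit. So does a compact quantum group that is monoidally equivalent to $K_q$, in which case $\Pi$ is a fiber functor. The intrinsic dimension $d$ of $\cD$ always satisfies
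\[
\dim U\le d(\Pi(U))\le \dim_qU .
\]
The lower extreme was settled by Neshveyev and Yamashita \cite{NY16,NY17}, building on Tomatsu's computation of the Poisson boundary \cite{Tom07}: such functors factor through the maximal torus. For $SU_q(2)$ there is an abundance of intermediate functors. Bichon, De Rijdt and Vaes \cite{BDRV06} classified its fiber functors, which give the free orthogonal quantum groups, and De Commer and Yamashita \cite{DCY15} classified its ergodic actions. In higher rank, one gets intermediate functors by first restricting to a Levi subgroup $\LL_J\subseteq K_q$, where $J$ is a subset of the Dynkin diagram. To our knowledge, it was not known whether there are others. We show that there are none.

\textbf{Theorem \ref{TheoFunctor}.} \textit{Every unitary tensor functor $\Pi:\Rep K_q\to\cD$ is of the form $\Pi_J\circ\mathrm{Res}$ for some $J$ and some $\Pi_J:\Rep\LL_J\to\cD$ which preserves the quantum dimension of every irreducible representation whose highest weight is orthogonal to the isolated nodes of $J$. In particular, if $K$ is simple of rank at least two, then $\Pi$ preserves all quantum dimensions or factors through a proper Levi subgroup.}

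For fiber functors, this reduces the problem of finding all compact quantum groups monoidally equivalent to $K_q$ to the Kac case and to rank one factors. For all but countably many $q$, the Kac case does not arise.

\textbf{Theorem \ref{TheoFiber}.} \textit{Let $K$ be simple of rank at least two, and let $F$ be a unitary fiber functor on $\Rep K_q$.
\begin{enumerate}
\item If the compact quantum group defined by $F$ is not of Kac type, then $F$ factors through a proper Levi subgroup.
\item If $q$ is not an algebraic integer, then $F$ factors through some $\LL_J$ where no two nodes of $J$ are adjacent.
\end{enumerate}}

Both results follow from a theorem on actions of the Drinfeld double of $K_q$, which is a quantization of the complex group $K_\C$. We prove it for all Levi subgroups in Theorem \ref{TheoMain}. Its main case is the following.

\textbf{Corollary \ref{CorSimple}.} \textit{Let $K$ be simple of rank at least two, and let $\cB$ be an ergodic braided-commutative Yetter--Drinfeld $K_q$-algebra. Then the $K_q$-invariant state of $\cB$ is $\hat K_q$-invariant, or $\cB$ contains a quantum flag manifold $\cO(\LL_J\backslash K_q)\neq\C$ as a Yetter--Drinfeld subalgebra.}

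In Theorem \ref{TheoAction} we apply this to the relative commutant $N'\cap(N\rtimes\hat K_q)$ of an action on a factor $N$. We also show that amenability of the dual action, in the sense of \cite{DCDR24}, forces this relative commutant to contain the full flag manifold. For faithful product type actions, the relative commutant of the fixed point algebra was determined by Tomatsu \cite{Tom15}.

Corollary \ref{CorSimple} is a quantum analogue of the theorem of Nevo and Zimmer \cite{NZ99,NZ02}: a stationary action of a higher rank simple Lie group preserves a probability measure or has a flag manifold as a factor. Boutonnet and Houdayer \cite{BH21} extended that theorem to actions of such groups on von Neumann algebras. We take the outline of the proof from these works. We choose a state invariant under an amenable subgroup, contract along a singular direction, and use a Mautner lemma. In our setting the amenable subgroup is $\hat K_q$, and the contraction is a quantum Markov chain that is absorbed by a vacuum projection in Soibelman's model of $L^\infty(K_q)$. The proof in \cite{NZ02} ends with a Gauss map, which sends a point to the Lie algebra of its stabilizer. In its place we use a second contraction along an adjacent root, followed by a computation in $SU_q(2)$.

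\textbf{Notation and conventions.} We write $\odot$ for the algebraic tensor product and $\bar\otimes$ for the von Neumann algebraic one. Our reference for compact quantum groups and C$^*$-tensor categories is \cite{NT13}. Tensor categories are rigid, have simple unit and are closed under subobjects. Representations are finite-dimensional and unitary. For a representation $U\in B(H_U)\odot\cO(\G)$, we write $U(\zeta,\zeta')=(\omega_{\zeta,\zeta'}\otimes\id)U$. Matrix entries are taken with respect to orthonormal bases of weight vectors. We put $\phi*\psi=(\phi\otimes\psi)\Delta$ for linear maps on $\cO(\G)$, and $\Phi$ denotes the Haar state.

\subsection{$q$-deformations and Levi subgroups}

Let $T\subseteq K$ be a maximal torus, with simple roots $\alpha_i$ and fundamental weights $\varpi_i$, $i\in I$. Put $P^+=\sum_i\N\varpi_i$. Short roots have square length $2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Each $i\in I$ gives a quantum subgroup $\Ss_i\cong SU_{q_i}(2)$ of $K_q$. For $J\subseteq I$, the \emph{Levi subgroup} $\LL_J$ is generated by $T$ and the $\Ss_j$, $j\in J$.Until the end of Section \ref{SecDich} we fix $J$ and write
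\[
\G=\LL_J,\qquad \cO=\cO(\G),\qquad Z=\textstyle\bigcap_{j\in J}\ker\alpha_j\subseteq T.
\]
The quantum group $\G$ is co-amenable, and $Z$ acts by scalars in each irreducible representation. A one-dimensional representation that is trivial on $Z$ is trivial, since its weight is both orthogonal to, and in the span of, the $\alpha_j$, $j\in J$.

We choose the positive roots so that the spin $\frac12$ representation of $\Ss_i$, in the basis formed by a highest and then a lowest weight vector, is
\[
\begin{pmatrix}a&-q_ic^*\\ c&a^*\end{pmatrix},\qquad ac=q_ica,\quad ac^*=q_ic^*a,\quad cc^*=c^*c.
\]
For $i\in J$, let $\varrho_i$ be the representation of $\cO$ on $\ell^2(\N)$ that factors through $\cO(\Ss_i)$, with
\[
\varrho_i(a)e_n=(1-q_i^{2n})^{1/2}e_{n-1},\qquad \varrho_i(c)e_n=q_i^ne_n.
\]
For $t\in T$, let $\chi_t$ be the corresponding character of $\cO$. Let $w_J$ be the longest element in the Weyl group of $J$. For $\mu\in P^+$, let $U_\mu$ be the irreducible representation of $\G$ with \emph{lowest} weight $-\mu$. It has a unit lowest weight vector $\eta_\mu$, and a unit highest weight vector $\xi_\mu$ of weight $-w_J\mu$.

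We use the following standard facts, see \cite[Chapter 3]{KS98} and, for the Haar state, \cite{RY01}. They pass from $K_q$ to $\G$, because $\G$ is the quotient by a finite central subgroup of the product of a torus and simply connected $q$-deformations.
\begin{itemize}
\item[(Q1)] Every irreducible representation of $C(\G)$ is equivalent to some $\chi_t*\varrho_{j_1}*\dots*\varrho_{j_l}$ with $j_1,\dots,j_l\in J$.
\item[(Q2)] Let $w_J=s_{i_1}\cdots s_{i_m}$ be a reduced expression, with associated positive roots $\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Then $\res_T*\varrho_{i_1}*\dots*\varrho_{i_m}$ extends to an isomorphism
\[
L^\infty(\G)\cong L^\infty(T)\bar\otimes B(\ell^2(\N^m)).
\]
Let $\ell_\mu$ be the diagonal operator $e_{\mathbf n}\mapsto\sum_kn_k(\mu,\gamma_k)e_{\mathbf n}$. It has spectrum in $\N$. Under this isomorphism,
\begin{equation}\label{EqZ}
U_\mu(\eta_\mu,\xi_\mu)=v_\mu\otimes q^{\ell_\mu}\qquad\text{for a unitary }v_\mu\in L^\infty(T).
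\end{equation}
\item[(Q3)] The coefficients $U_\mu(\zeta,\eta_\mu)$, $\mu\in P^+$, generate $\cO$ as a $*$-algebra.
\item[(Q4)] For every representation $V$, one of the two braidings is an intertwiner $U_\mu\otimes V\to V\otimes U_\mu$ sending $\eta_\mu\otimes v$ to $q^{\epsilon(\mu,\wt v)}v\otimes\eta_\mu$ for each weight vector $v$. Here $\epsilon$ is a fixed sign.
\end{itemize}

\begin{Lem}\label{LemModel}
\begin{enumerate}
\item If $\zeta\perp\eta_\mu$ is a weight vector of $U_\mu$, then $U_\mu(\zeta,\xi_\mu)$ maps each eigenspace of $\ell_\mu$ into the sum of the eigenspaces with strictly smaller eigenvalue.
\item For $i\in J$, the state $\omega_i=\omega_{e_0,e_0}\circ\varrho_i$ has invertible image $(\id\otimes\omega_i)U$ in every representation $U$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The operator $(\id\otimes\varrho_i)U$ sends $v\otimes e_n$ to a combination of vectors $v'\otimes e_{n'}$ with
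\begin{equation}\label{EqWeight}
\wt v'+n'\alpha_i=s_i(\wt v)+n\alpha_i.
\end{equation}
Indeed, this is visible for spin $\frac12$, and it passes to tensor products and subrepresentations. Applying \eqref{EqWeight} $m$ times, we see that $U_\mu(\zeta,\xi_\mu)$ changes $\sum_kn_k\gamma_k$ by $-(\mu+\wt\zeta)$. So it changes $\ell_\mu$ by $-(\mu,\mu+\wt\zeta)$. This is negative, as $|\wt\zeta|\le|\mu|$ and $\wt\zeta\ne-\mu$.

(2) It suffices to treat the spin $l$ representation $u^l$ of $\Ss_i$. By \eqref{EqWeight}, the matrix $(\id\otimes\omega_i)u^l$ is anti-diagonal. The entry $u^l_{-r,r}$ is $c^{2|r|}$ or $(c^*)^{2|r|}$ times a polynomial of degree $l-|r|$ in $c^*c$. For fixed $r$, the Schur orthogonality relations make these polynomials orthogonal for a measure with infinite support in $[0,1]$. Hence their zeros lie in $(0,1)$, and they do not vanish at the eigenvalue $1$ of $\varrho_i(c^*c)$ on $e_0$.
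\end{proof}

The next lemma is a known consequence of (Q1).

\begin{Lem}\label{LemSubgroup}
A proper closed quantum subgroup $\Hh\subsetneq\G$ that contains $Z$ is contained in $\LL_{J'}$ for some $J'\subsetneq J$.
\end{Lem}
\begin{proof}
Suppose not, and let $j\in J$. Then some representation as in (Q1) that involves the index $j$ factors through $C(\Hh)$. The counit factors through each $\varrho_i$. Applying it to all legs, or to all legs but one, shows that $\chi_t$ and $\chi_t*\varrho_j$ factor through $C(\Hh)$. Hence so does $\varrho_j$. The characters $\chi_s$ with $s\in T\cap\Ss_j$ factor through $\varrho_j$, and thus through $C(\Hh)$. These circles generate $T$ together with $Z$. So the faithful representation in (Q2) factors through $C(\Hh)$, and $\Hh=\G$.
\end{proof}

\subsection{Yetter--Drinfeld algebras}

Let $\cB$ be the algebraic core of an action of $\G$ on a unital C$^*$-algebra, with coaction $\delta:\cB\to\cB\odot\cO$, $\delta(b)=b_{(0)}\otimes b_{(1)}$. An action of $\hat\G$ on $\cB$ is a family of unital $*$-homomorphisms $\beta_U:\cB\to B(H_U)\odot\cB$, natural in $U$, which is the identity for the trivial representation and satisfies $\beta_{U\otimes V}=(\id\otimes\beta_V)\beta_U$. Equivalently, it is a right $\cO$-module structure, given by $b\act U(\zeta,\zeta')=\beta_U(b)_{\zeta\zeta'}$.

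\begin{Def}
We call $\cB$ a \emph{braided-commutative Yetter--Drinfeld $\G$-algebra} if, for all $U$ and all $b,b'\in\cB$,
\begin{align}
(\id\otimes\delta)\beta_U(b)&=U_{13}^*\,(\beta_U\otimes\id)(\delta(b))\,U_{13},\label{EqYD}\\
b'b&=b_{(0)}\,(b'\act b_{(1)}).\label{EqBC}
\end{align}
It is \emph{ergodic} if $\cB^\G=\C$. A state $\lambda$ is \emph{$\hat\G$-invariant} if $(\id\otimes\lambda)\beta_U(b)=\lambda(b)1$ for all $U$ and $b$.
\end{Def}

The basic example is $\cO(\Hh\backslash\G)$ for a closed quantum subgroup $\Hh$, with $\delta=\Delta$ and $\beta_U(b)=U^*(1\otimes b)U$. If $\cB$ is ergodic, then $\nu=(\id\otimes\Phi)\delta$ is its unique $\G$-invariant state. This state is faithful, and the spectral subspaces of $\cB$ are finite-dimensional \cite{Boc95}. Every state on $\cB$ has a bounded GNS-representation.

We need two results from \cite{NY14}, which we state in right-handed form.
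\begin{itemize}
\item[(Y1)] \cite[Theorem 2.1]{NY14} For every unitary tensor functor $\Pi:\Rep\G\to\cD$, there is an ergodic braided-commutative Yetter--Drinfeld algebra $\cB$ such that
\[
\cD(\Pi U,\Pi V)=\{t\in B(H_U,H_V)\odot\cB\mid(\id\otimes\delta)t=V_{13}^*t_{12}U_{13}\},
\]
with $1_W\otimes t=t_{23}$ and $t\otimes1_W=(\id\otimes\beta_W)(t)$. An embedding of Yetter--Drinfeld algebras $\cO(\Hh\backslash\G)\to\cB$ gives a factorization of $\Pi$ through $\mathrm{Res}:\Rep\G\to\Rep\Hh$.
\item[(Y2)] \cite[Theorem 3.1]{NY14} Every unital Yetter--Drinfeld $*$-subalgebra of $\cO$ is of the form $\cO(\Hh\backslash\G)$.
\end{itemize}

By \eqref{EqYD}, the action of $Z$ commutes with $\act$. So the fixed point algebra $\cB^Z$ is a Yetter--Drinfeld subalgebra.

\section{Invariant states and a Mautner lemma}\label{SecMautner}

Throughout this section, $\cB$ is an ergodic braided-commutative Yetter--Drinfeld $\G$-algebra.

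\begin{Lem}\label{LemState}
\begin{enumerate}
\item There is a state on $\cB$ that is invariant under $\hat\G$ and $T$.
\item Let $\lambda$ be a $\hat\G$-invariant state with GNS-representation $\pi$, and put $\cN=\pi(\cB)''$. Then $\lambda$ is faithful on $\cN$, and each $\beta_U$ induces a normal $*$-homomorphism $\cN\to B(H_U)\otimes\cN$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) As $\G$ is co-amenable, there is a two-sided invariant mean on $\ell^\infty(\hat\G)=\prod_UB(H_U)$. Applying it to $((\id\otimes\nu)\beta_U(b))_U$ defines a $\hat\G$-invariant state. By \eqref{EqYD}, its translates under $T$ are again $\hat\G$-invariant, so we can average over $T$.

(2) Let $\Omega$ be the GNS-vector. Invariance of $\lambda$ gives
\begin{equation}\label{EqIsom}
\sum_\zeta\lambda\big(\beta_U(b)_{\zeta\zeta'}^*\,\beta_U(b)_{\zeta\zeta'}\big)=\lambda(b^*b).
\end{equation}
So $\pi(b)\Omega\mapsto\pi(b\act x)\Omega$ is well-defined and bounded for each $x\in\cO$. By \eqref{EqBC}, the right multiplications $\pi(b')\Omega\mapsto\pi(b'b)\Omega$ are then bounded. They commute with $\cN$, so $\Omega$ is cyclic for $\cN'$ and separating for $\cN$. Finally, $(\id\otimes\pi)\beta_U$ pulls back the faithful normal state $\mathrm{tr}\otimes\lambda$ to $\lambda$. Hence it descends to $\pi(\cB)$ and extends normally.
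\end{proof}

Fix $\lambda$, $\pi$ and $\cN$ as in Lemma \ref{LemState}.(2). For $\mu\in P^+$, put
\[
\sS_\mu:\cN\to\cN,\qquad \sS_\mu(n)=\beta_{U_\mu}(n)_{\eta_\mu\eta_\mu}.
\]
These are normal $\lambda$-preserving ucp maps. They satisfy $\sS_\mu\sS_{\mu'}=\sS_{\mu+\mu'}$, since $\eta_\mu\otimes\eta_{\mu'}$ is a lowest weight vector.

\begin{Lem}\label{LemMautner}
Let $n\in\cN$ satisfy $\sS_\mu(n)=\theta n$ with $|\theta|=1$, and write $\eta=\eta_\mu$.
\begin{enumerate}
\item We have $\beta_{U_\mu}(n)_{\zeta\eta}=0=\beta_{U_\mu}(n)_{\eta\zeta}$ for all $\zeta\perp\eta$.
\item We have $\sS_\mu(n\act x)=\theta\,(n\act x)$ for all $x\in\cO$.
\end{enumerate}
Moreover, if $\sS_\mu(n)=n$ for all $\mu\in P^+$, then $n\act x=\varepsilon(x)n$ for all $x\in\cO$.
\end{Lem}
\begin{proof}
(1) In \eqref{EqIsom} with $b=n$ and $\zeta'=\eta$, the term $\zeta=\eta$ already equals the right hand side. The other terms vanish, and $\lambda$ is faithful. For the second equality, apply the first one to $n^*$.

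(2) By (1), for any representation $V$ and any weight vector $v$,
\[
\beta_{U_\mu\otimes V}(n)(\eta\otimes v\otimes1)=\theta\,\eta\otimes\beta_V(n)(v\otimes1).
\]
Apply the intertwiner from (Q4), use naturality of $\beta$, and take the component at $v'\otimes\eta$. For $y=\beta_V(n)_{v'v}$ this gives
\[
\sS_\mu(y)=\theta r\,y,\qquad r=q^{\epsilon(\mu,\wt v'-\wt v)}.
\]
The same formula for $n^*$ and $y^*=\beta_V(n^*)_{vv'}$ reads $\sS_\mu(y^*)=\bar\theta r^{-1}y^*$. As $\sS_\mu$ is $*$-preserving, $y=0$ or $r=1$.

For the last claim, the elements $x$ with $n\act x=\varepsilon(x)n$ form a subalgebra of $\cO$. Write $u=U_\mu$. By (1), this subalgebra contains all $u_{\zeta\eta}$ and $u_{\eta\zeta}$. Letting the identity $\sum_\zeta u_{\eta\zeta}u_{\zeta'\zeta}^*=\langle\eta,\zeta'\rangle1$ act on $n$ shows that it also contains all $u_{\zeta'\eta}^*$. Now use (Q3).
\end{proof}

Let $\Sigma\subseteq J$ have at most one element, and put $P_\Sigma=\sum_{i\in I\setminus\Sigma}\N\varpi_i$. For a character $\theta:P_\Sigma\to\mathbb T$, define
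\begin{align*}
\cN(\Sigma,\theta)&=\{n\in\cN\mid \sS_\mu(n)=\theta(\mu)n\text{ for all }\mu\in P_\Sigma\},\\
\cB(\Sigma,\theta)&=\{b\in\cB\mid(\pi\otimes\id)\delta(b)\in\cN(\Sigma,\theta)\odot\cO\}.
\end{align*}
By Lemma \ref{LemMautner}, the space $\cN(\Sigma,\theta)$ is stable under $\act$, and
\[
\cN(\Sigma,\theta)^*=\cN(\Sigma,\bar\theta),\qquad \cN(\Sigma,\theta)\cN(\Sigma,\theta')\subseteq\cN(\Sigma,\theta\theta').
\]
The spaces $\cB(\Sigma,\theta)$ are subcomodules and obey the same two rules. By \eqref{EqYD}, they are stable under $\act$. In particular, $\cB(\Sigma,1)$ is a Yetter--Drinfeld subalgebra, and $\pi$ maps it into $\cN(\Sigma,1)$.

\begin{Lem}\label{LemFlag}
Assume that $\cB=\cB^Z$.
\begin{enumerate}
\item If $\cB(\emptyset,1)\neq\C$, then $\cO(\LL_{J'}\backslash\G)$ embeds into $\cB$ as a Yetter--Drinfeld algebra for some $J'\subsetneq J$.
\item If $\cB(\emptyset,1)=\C$, then $\cB(\emptyset,\theta)\subseteq\C$ for every $\theta$.
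\end{enumerate}
\end{Lem}
\begin{proof}
(1) Put $\cC=\cB(\emptyset,1)$. By Lemma \ref{LemMautner}, $\hat\G$ acts trivially on $\pi(\cC)$. So $\pi(\cC)$ is commutative by \eqref{EqBC}. Let $\chi$ be a character of its norm closure. Then
\[
\phi=(\chi\pi\otimes\id)\delta:\cC\to\cO
\]
is a $*$-homomorphism that intertwines the coactions, and by \eqref{EqYD} also the $\hat\G$-actions. It is injective, because $\Phi\circ\phi=\nu$. By (Y2), its image is $\cO(\Hh\backslash\G)$ for some $\Hh$. This subgroup is proper as $\cC\ne\C$, and it contains $Z$ as $\cC=\cC^Z$. By Lemma \ref{LemSubgroup}, the image contains some $\cO(\LL_{J'}\backslash\G)$ with $J'\subsetneq J$.

(2) For $b,b'\in\cB(\emptyset,\theta)$, the elements $b^*b'$ and $b'b^*$ are scalars. So a non-zero $b$ is a multiple of a unitary and spans $\cB(\emptyset,\theta)$. This line is a representation of $\G$ that is trivial on $Z$, hence trivial. By ergodicity, $b\in\C$.
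\end{proof}

\section{The dichotomy}\label{SecDich}

In the first two subsections, we keep the notation of Section \ref{SecMautner}.

\subsection{Contraction along a singular direction}

Fix an invariant mean $\LIM$ on each of the semigroups $P_\Sigma$. Taking means in the $\sigma$-weak topology, we get maps
\[
E_{\Sigma,\theta}:\cN\to\cN(\Sigma,\theta),\qquad E_{\Sigma,\theta}(n)=\LIM_{\mu\in P_\Sigma}\overline{\theta(\mu)}\,\sS_\mu(n).
\]

\begin{Prop}\label{PropContract}
Let $\cC\subseteq\cB$ be a Yetter--Drinfeld subalgebra with $\cC\cap\cB(\Sigma,\theta)\subseteq\C$. Then
\[
(E_{\Sigma,\theta}\circ\pi\otimes\res_{\LL_\Sigma})\delta(b)\in\C\qquad\text{for all }b\in\cC.
\]
In particular, the following hold.
\begin{enumerate}
\item If $\cC\cap\cB(\{i\},1)=\C$, then $\lambda|_\cC$ is $\LL_{\{i\}}$-invariant.
\item If $\cC\cap\cB(\emptyset,\theta)\subseteq\C$, then $E_{\emptyset,\theta}(\pi(\cC))\subseteq\C$.
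\end{enumerate}
\end{Prop}
\begin{proof}
Put $\cM=\cN\bar\otimes L^\infty(\G)$ and $\iota=(\pi\otimes\id)\delta:\cB\to\cM$. The formula
\[
\tilde\beta_U(F)=U_{13}^*(\beta_U\otimes\id)(F)U_{13}
\]
defines an action of $\hat\G$ on $\cM$, and $\iota$ is equivariant by \eqref{EqYD}. Put $\sT_\mu(F)=\tilde\beta_{U_\mu}(F)_{\xi_\mu\xi_\mu}$. These are normal ucp maps on $\cM$ with $\sT_\mu\sT_{\mu'}=\sT_{\mu+\mu'}$. They preserve $\iota(\cC)$ and $1\otimes L^\infty(\G)$. By Lemma \ref{LemMautner}.(2), they also preserve the $\sigma$-weak closure $\cM_\theta$ of $\cN(\Sigma,\theta)\odot L^\infty(\G)$.

We use the model (Q2). If $\Sigma=\{i\}$, we choose the reduced expression with $i_1=i$, so that $\gamma_1=\alpha_i$. Let $p\in L^\infty(\G)\subseteq\cM$ be the projection onto the span of the $e_{\mathbf n}$ with $n_k=0$ for all $k>|\Sigma|$. Then $\ell_\mu p=0$ for all $\mu\in P_\Sigma$. For $\mu_0=\sum_{l\notin\Sigma}\varpi_l$, the projection $p$ is exactly the kernel projection of $\ell_{\mu_0}$.

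\emph{Step 1: on the corner defined by $p$, the map $\sT_\mu$ acts as $\sS_\mu$.} Let $\mu\in P_\Sigma$. By Lemma \ref{LemModel}.(1) and \eqref{EqZ}, we have $U_\mu(\xi_\mu\otimes p)=\eta_\mu\otimes v_\mu p$, where $v_\mu$ is a central unitary. Therefore
\begin{equation}\label{EqCorner}
p\,\sT_\mu(F)\,p=(\sS_\mu\otimes\id)(pFp),\qquad F\in\cM,\ \mu\in P_\Sigma.
\end{equation}

\emph{Step 2: the corner is absorbing.} Write $\sT=\sT_{\mu_0}$. We claim that $\sT^n(1-p)\to0$ $\sigma$-weakly. By \eqref{EqCorner}, we have $p\sT(p)p=p$, so $\sT(p)\ge p$. Hence $\sT^n(1-p)$ decreases to a positive element $G\in L^\infty(\G)$ with $\sT(G)=G$ and $Gp=0$.

Let $Q_k$ be the spectral projection of $\ell_{\mu_0}$ at $k$. Let $k\ge1$, and suppose that $GQ_l=0$ for all $l<k$. We have
\[
G=\sum_\zeta U_{\mu_0}(\zeta,\xi_{\mu_0})^*\,G\,U_{\mu_0}(\zeta,\xi_{\mu_0}).
\]
Compress this by $Q_k$. The terms with $\zeta\perp\eta_{\mu_0}$ vanish by Lemma \ref{LemModel}.(1). So \eqref{EqZ} gives $Q_kGQ_k=q^{2k}Q_kGQ_k$, and hence $GQ_k=0$. By induction, $G=0$. From the claim and the Cauchy--Schwarz inequality, we obtain
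\begin{equation}\label{EqAbsorb}
\sT^n(F-pFp)\to0\quad\sigma\text{-weakly},\qquad F\in\cM.
\end{equation}

\emph{Step 3: the limit is a scalar.} Let $b\in\cC$, and put
\[
F=\LIM_{\mu\in P_\Sigma}\overline{\theta(\mu)}\,\sT_\mu(\iota(b)).
\]
Then $F$ lies in the $\sigma$-weak closure of $\iota(\cC)$, and $\sT(F)=\theta(\mu_0)F$. By \eqref{EqCorner},
\begin{equation}\label{EqLimit}
pFp=(E_{\Sigma,\theta}\otimes\id)(p\,\iota(b)\,p)\in\cN(\Sigma,\theta)\odot L^\infty(\G).
\end{equation}
By \eqref{EqAbsorb}, $F$ is the $\sigma$-weak limit of $\theta(\mu_0)^{-n}\sT^n(pFp)$. So $F\in\cM_\theta$.

Consider the spectral projections of the $\G$-action $\id\otimes\Delta$ on $\cM$. They are normal and preserve $\cM_\theta$, and each maps $\iota(\cC)$ onto a finite-dimensional subspace of $\iota(\cC)$. So every spectral component of $F$ lies in
\[
\iota(\cC)\cap\cM_\theta=\iota(\cC\cap\cB(\Sigma,\theta))\subseteq\C.
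\]
Hence $F\in\C$.

\emph{Step 4: conclusion.} Put $\omega=\omega_{i_{|\Sigma|+1}}*\dots*\omega_{i_m}$ and $M=(\id\otimes\omega)\delta$. By Lemma \ref{LemModel}.(2), $M$ is a bijection of $\cC$. Let $\rho=\res_T$ if $\Sigma=\emptyset$, and $\rho=\res_T*\varrho_i$ if $\Sigma=\{i\}$. By (Q2) for $\LL_\Sigma$, the map $\rho$ is $\res_{\LL_\Sigma}$ followed by a faithful representation of $\cO(\LL_\Sigma)$. Dropping the legs on which $p$ has rank one, we have
\[
p\,\iota(b)\,p=(\pi\otimes\rho)\delta(Mb).
\]
So \eqref{EqLimit} and Step 3 prove the first assertion for $Mb$, which is an arbitrary element of $\cC$.

For (1), apply $\lambda$ to the first leg and use $\lambda\circ E_{\Sigma,1}=\lambda$. This shows that $(\lambda\otimes\res_{\LL_{\{i\}}})\delta(b)$ is a scalar, and the counit identifies it as $\lambda(b)$. For (2), apply the counit to the second leg.
\end{proof}

\subsection{Two adjacent roots}

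The rank hypothesis enters through the following lemma.

\begin{Lem}\label{LemAdjacent}
Let $i,j\in J$ be adjacent, and put $k=-\langle\alpha_j,\alpha_i^\vee\rangle\geq1$ and $\cC=\cB(\{i\},1)$. If $\lambda|_\cC$ is $\Ss_j$-invariant, then $\sS_{\varpi_i}^k$ is the identity on $\pi(\cC)$.
\end{Lem}
\begin{proof}
Since $\lambda|_\cC$ is $\Ss_j$-invariant and $\lambda$ is faithful on $\cN$, the restriction of $\delta$ to $\Ss_j$ descends to a coaction
\[
\delta_j:\pi(\cC)\to\pi(\cC)\odot\cO(\Ss_j).
\]
Put $W=U_{\varpi_j}$ and $\eta=\eta_{\varpi_j}$, and let $w$ be the restriction of $W$ to $\Ss_j$. The vector $\eta$ generates a spin $\frac12$ subrepresentation $H'$ of $w$, and $w_{\eta\eta}=a^*$. For $n\in\pi(\cC)$, equation \eqref{EqYD} becomes
\begin{equation}\label{EqYDj}
w_{13}\,(\id\otimes\delta_j)\beta_W(n)=(\beta_W\otimes\id)(\delta_j(n))\,w_{13}.
\end{equation}
As $j\ne i$, the map $\sS_{\varpi_j}$ is the identity on $\pi(\cC)$. By Lemma \ref{LemMautner}.(1), the $(\eta,\eta)$-entry of \eqref{EqYDj} reads
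\[
(1\otimes a^*)\delta_j(n)=\delta_j(n)(1\otimes a^*).
\]
Applying this also to $n^*$, we see that $\delta_j(n)$ commutes with $1\otimes a$ and $1\otimes a^*$.

Only the scalars in $\cO(\Ss_j)$ commute with both $a$ and $a^*$. Indeed, use the basis of monomials $a^rc^s(c^*)^t$ and $(a^*)^rc^s(c^*)^t$. Commuting with $c^*c=1-a^*a$ forces $r=0$, and commuting with $a$ then forces $s=t=0$.

So $\delta_j$ is trivial, and \eqref{EqYDj} says that $\beta_W(n)$ commutes with the representation of $\Ss_j$ on $H_W$. Hence $\beta_W(n)(v\otimes1)=v\otimes n$ for all $v\in H'$. It follows that
\begin{equation}\label{EqSquare}
\beta_{W\otimes W}(n)(\zeta\otimes1)=\zeta\otimes n,\qquad\zeta\in H'\otimes H',\ n\in\pi(\cC).
\end{equation}

Let $\zeta$ be a unit $\Ss_j$-invariant vector in $H'\otimes H'$. In terms of the Chevalley generators, $H'$ is spanned by $\eta$ and $E_j\eta$. So it is killed by $F_l$ for all $l\in J\setminus\{j\}$. Hence $\zeta$ is a lowest weight vector for $\G$. Its weight is $-\kappa$, where
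\[
\kappa=2\varpi_j-\alpha_j=k\varpi_i+\sum_{l\in I\setminus\{i,j\}}\big(-\langle\alpha_j,\alpha_l^\vee\rangle\big)\varpi_l\in P^+.
\]
By \eqref{EqSquare}, $\sS_\kappa$ is the identity on $\pi(\cC)$. So is $\sS_{\varpi_l}$ for every $l\ne i$, and the lemma follows.
\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{TheoMain}
Let $\G=\LL_J$, and let $\cB$ be an ergodic braided-commutative Yetter--Drinfeld $\G$-algebra. Then at least one of the following holds.
\begin{enumerate}
\item For some $J'\subsetneq J$, the Yetter--Drinfeld algebra $\cO(\LL_{J'}\backslash\G)$ embeds into $\cB$.
\item Every $\hat\G$-invariant state on $\cB^Z$ is $\LL_{\{i\}}$-invariant for each $i\in J$ that has a neighbor in $J$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We may assume that $\cB=\cB^Z$ and that (1) fails. Let $\lambda$ be a $\hat\G$-invariant state. By Lemma \ref{LemFlag},
\begin{equation}\label{EqTrivial}
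\cB(\emptyset,\theta)\subseteq\C\qquad\text{for all }\theta.
\end{equation}
Let $i,j\in J$ be adjacent, and put $\cC=\cB(\{i\},1)$. Since $P_{\{i\}}+P_{\{j\}}=P^+$, we have
\[
\cC\cap\cB(\{j\},1)=\cB(\emptyset,1)=\C.
\]
By Proposition \ref{PropContract}.(1), the state $\lambda|_\cC$ is $\LL_{\{j\}}$-invariant. By Lemma \ref{LemAdjacent}, $\sS_{\varpi_i}$ has finite order on $\pi(\cC)$, while the other $\sS_{\varpi_l}$ act trivially there. So each $n\in\pi(\cC)$ is a finite sum of joint eigenvectors of the $\sS_\mu$, and these are the elements $E_{\emptyset,\theta}(n)$. They are scalars by \eqref{EqTrivial} and Proposition \ref{PropContract}.(2).

Thus $\pi(\cC)=\C$. As $\cC$ is a subcomodule, this gives $\cC\subseteq\cB(\emptyset,1)=\C$. So $\cB(\{i\},1)=\C$, and Proposition \ref{PropContract}.(1), applied to $\cB$ itself, shows that $\lambda$ is $\LL_{\{i\}}$-invariant.
\end{proof}

\begin{Cor}\label{CorSimple}
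Let $K$ be simple of rank at least two, and let $\cB$ be an ergodic braided-commutative Yetter--Drinfeld $K_q$-algebra. Then the $K_q$-invariant state $\nu$ is $\hat K_q$-invariant, or $\cO(\LL_J\backslash K_q)$ embeds into $\cB$ as a Yetter--Drinfeld algebra for some $J\subsetneq I$.
\end{Cor}
\begin{proof}
Suppose that there is no such embedding. By Lemma \ref{LemState} and Theorem \ref{TheoMain}, some $\hat K_q$-invariant state on $\cB^Z$ is invariant under all $\LL_{\{i\}}$. It is then $K_q$-invariant, so it equals $\nu|_{\cB^Z}$. The other $Z$-isotypic components of $\cB$ are stable under $\act$ and are killed by $\nu$. So $\nu$ is $\hat K_q$-invariant on all of $\cB$.
\end{proof}

\section{Applications}

\subsection{Tensor functors}

\begin{Theorem}\label{TheoFunctor}
Let $K$ be compact, simply connected and semisimple, and let $\Pi:\Rep K_q\to\cD$ be a unitary tensor functor. Then there are $J\subseteq I$ and a unitary tensor functor $\Pi_J:\Rep\LL_J\to\cD$ such that $\Pi\cong\Pi_J\circ\mathrm{Res}$ and
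\[
d(\Pi_J(U))=\dim_qU
\]
for every irreducible representation $U$ of $\LL_J$ whose highest weight is orthogonal to the isolated nodes of $J$. Here $\dim_q$ is the quantum dimension for $\LL_J$.

In particular, if $K$ is simple of rank at least two, then $\Pi$ preserves all quantum dimensions or factors through a proper Levi subgroup.
\end{Theorem}
\begin{proof}
Let $J$ be minimal among the subsets for which a factorization $\Pi\cong\Pi_J\circ\mathrm{Res}$ exists. Let $\cB$ be the Yetter--Drinfeld $\LL_J$-algebra that (Y1) associates with $\Pi_J$. By minimality, alternative (1) of Theorem \ref{TheoMain} fails. So there is a $\hat\LL_J$-invariant state $\lambda$ on $\cB^Z$ that is $\LL_{\{i\}}$-invariant for every non-isolated $i\in J$.

Let $U$ be as in the statement, and let $t$ be an endomorphism of $\Pi_J(U)$. As $Z$ acts on $H_U$ by scalars, $t\in B(H_U)\odot\cB^Z$. Put $x=(\id\otimes\lambda)t$. The identity $(\id\otimes\delta)t=U_{13}^*t_{12}U_{13}$ shows that $x$ commutes with $\Ss_i$ for each non-isolated $i\in J$. The remaining $\Ss_j$, $j\in J$, act trivially on $H_U$. So $x$ is a scalar.

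Let $R:1\to\bar U\otimes U$ and $\bar R:1\to U\otimes\bar U$ be a standard solution of the conjugate equations in $\Rep\LL_J$. The morphisms $R^*(1\otimes t)R$ and $\bar R^*(t\otimes1)\bar R$ are scalars, so we can compute them by applying $\lambda$. As $t\otimes1=(\id\otimes\beta_{\bar U})(t)$ and $\lambda$ is $\hat\LL_J$-invariant, we find
\[
R^*(1\otimes t)R=x\|R\|^2=x\|\bar R\|^2=\bar R^*(t\otimes1)\bar R.
\]
Equality of these two functionals for all $t$ means that $(R,\bar R)$ remains standard in $\cD$ \cite[Section 2.2]{NT13}. Hence $d(\Pi_J(U))=\|R\|^2=\dim_qU$.
\end{proof}

As an illustration, let $V$ be the defining representation of $SU_q(n)$, and put $[k]_q=(q^k-q^{-k})/(q-q^{-1})$. Levi subgroups correspond to compositions $n=n_1+\dots+n_s$, and $V$ splits into blocks of sizes $n_b$. So for every unitary tensor functor $\Pi$, there is a composition with
\[
d(\Pi(V))=d_1+\dots+d_s,\qquad d_b=[n_b]_q\ \text{ if }n_b\neq2,\qquad 2\le d_b\le[2]_q\ \text{ if }n_b=2.
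\]
Moreover, $\Pi(V)$ is a direct sum of objects with these dimensions.

\subsection{Monoidal equivalence}

The compact quantum groups monoidally equivalent to $K_q$ are those defined by the unitary fiber functors $F$ on $\Rep K_q$ \cite{BDRV06}. Such a quantum group is of Kac type if and only if $\dim F(U)=\dim_qU$ for all $U$.

\begin{Theorem}\label{TheoFiber}
Let $K$ be simple of rank at least two, and let $F$ be a unitary fiber functor on $\Rep K_q$.
\begin{enumerate}
\item If the compact quantum group defined by $F$ is not of Kac type, then $F$ factors through a proper Levi subgroup.
\item If $q$ is not an algebraic integer, then $F$ factors through some $\LL_J$ where no two nodes of $J$ are adjacent.
\end{enumerate}
\end{Theorem}
\begin{proof}
Statement (1) is the last part of Theorem \ref{TheoFunctor}, for $\cD$ the category of finite-dimensional Hilbert spaces.

For (2), take $J$ as in Theorem \ref{TheoFunctor}, and suppose that $i\in J$ is not isolated. Let $U$ be the irreducible representation of $\LL_J$ with highest weight $\varpi_i$. Then $\dim_qU$ is an integer. On the other hand, it is the sum of $q^{(\mu,2\rho_J)}$ over the weights $\mu$ of $U$, counted with multiplicity, where $2\rho_J$ is the sum of the positive roots of $J$. This is a Laurent polynomial in $q$ with integer coefficients, and its top term is $q^{(\varpi_i,2\rho_J)}$, with coefficient one and positive exponent. So $q$ is an algebraic integer.
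\end{proof}

For $SU_q(3)$, the two maximal proper Levi subgroups are isomorphic to $U_q(2)$. Compact quantum groups with the fusion rules of $U(2)$ were determined by Mrozinski \cite{Mro14}. By Theorem \ref{TheoFiber}, the fiber functors of $U_q(2)$ account for all non-Kac compact quantum groups monoidally equivalent to $SU_q(3)$. If $q^2+q^{-2}$ is not an integer, then neither is $[3]_q$, so there are no others.

Statement (1) fails in rank one. For $q+q^{-1}>3$ there are non-Kac fiber functors on $\Rep SU_q(2)$ that send the defining representation to $\C^3$ \cite{BDRV06}, and these cannot factor through the torus.

\subsection{Actions on factors}

Let $\hat K_q$ act on a factor $N$, and let $\delta$ be the dual action of $K_q$ on $A=N\rtimes\hat K_q$. By biduality, every $K_q$-action whose crossed product is a factor has this form after stabilization. The algebra $A$ contains $L^\infty(K_q)$ equivariantly. We write $X_U\in B(H_U)\otimes A$ for the corresponding copy of a representation $U$, so that $(\id\otimes\delta)X_U=(X_U)_{12}U_{13}$.

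Let $\cQ$ be the algebraic core of $N'\cap A$, and put $\beta_U(b)=X_U^*(1\otimes b)X_U$. Since $X_U(1\otimes N)X_U^*\subseteq B(H_U)\otimes N$, this defines an action of $\hat K_q$ on $\cQ$, and \eqref{EqYD} is immediate. The core of $A$ is spanned by the products $nx$ with $n\in N$ and $x\in\cO(K_q)$. For $b'\in\cQ$ we have
\[
b'nx=nb'x=nx_{(1)}S(x_{(2)})b'x_{(3)},
\]
which gives \eqref{EqBC}. As $N$ is a factor, $\cQ$ is ergodic. Its invariant state $\nu$ is the restriction of the canonical expectation $A\to N$.

Following \cite{DCDR24}, the action $\delta$ is \emph{amenable} if there is a $K_q$-equivariant conditional expectation from $A\bar\otimes L^\infty(K_q)$ onto $\delta(A)$.

\begin{Theorem}\label{TheoAction}
Let $K$ be simple of rank at least two, and let $N$, $A$ and $\cQ$ be as above.
\begin{enumerate}
\item The state $\nu$ on $\cQ$ is $\hat K_q$-invariant, or $\cQ$ contains $\cO(\LL_J\backslash K_q)$ as a Yetter--Drinfeld subalgebra for some $J\subsetneq I$.
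\item If $\delta$ is amenable, then $\cQ$ contains $\cO(T\backslash K_q)$ as a Yetter--Drinfeld subalgebra.
\end{enumerate}
\end{Theorem}
\begin{proof}
Statement (1) is Corollary \ref{CorSimple}.

For (2), let $E$ be an equivariant conditional expectation as above, and define $\psi$ on $\cO(K_q)$ by $\delta(\psi(x))=E(1\otimes x)$. As $1\otimes x$ commutes with $\delta(N)$, this is a $K_q$-equivariant ucp map into $\cQ$. Moreover,
\[
U_{13}^*(1\otimes1\otimes x)U_{13}=(\id\otimes\delta)(X_U)^*\,(1\otimes1\otimes x)\,(\id\otimes\delta)(X_U),
\]
so the bimodule property of $E$ shows that $\psi$ is $\hat K_q$-equivariant.

Let $\lambda$ be a state on $\cQ$ as in Lemma \ref{LemState}.(1). Then $\mathcal P=(\lambda\otimes\id)\delta$ is a ucp map $\cQ\to\cO(T\backslash K_q)$ that is equivariant for both actions. It is faithful, since $\Phi\circ\mathcal P=\nu$. The composition $\mathcal P\psi=(\lambda\psi\otimes\id)\Delta$ extends to an equivariant ucp map on $C(T\backslash K_q)$. By \cite{HHN22}, this algebra is the Furstenberg--Hamana boundary of the Drinfeld double, so the identity is the only such map. Hence, for $x\in\cO(T\backslash K_q)$,
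\[
x^*x=\mathcal P\psi(x^*x)\ge\mathcal P(\psi(x)^*\psi(x))\ge x^*x.
\]
By faithfulness, $\psi(x^*x)=\psi(x)^*\psi(x)$. So $\psi$ restricts to an injective $*$-homomorphism on $\cO(T\backslash K_q)$.
\end{proof}

The proof of (2) does not use the rank hypothesis. In particular, $\delta$ is never amenable when $N'\cap A=\C$.

\section{Outlook}

We have reduced the unitary tensor functors on $\Rep K_q$ to two kinds of ingredients: functors that preserve quantum dimensions, and functors on rank one factors. We have not classified the first kind. In the analogy with Lie groups they correspond to measure preserving actions, and the Kac type fiber functors among them correspond to lattices. When $J$ has several isolated nodes, a fiber functor on $\Rep\LL_J$ also involves commutation data between the rank one factors, which we have not described.

Simplicity of the unit is used to make $\cB$ ergodic. A general ergodic action of $K_q$ gives a module category, and so a functor into a tensor category whose unit is not simple. Such actions are not covered by Theorem \ref{TheoFunctor}. It would be interesting to know which of them obey a similar dichotomy, and to describe the amenable ones.

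\end{document}
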